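\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\begin{document}
\title{Real parts of compact complex threefolds\\ with trivial canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed connected $3$-manifold is the fixed locus of an antiholomorphic involution on a compact complex threefold with trivial canonical bundle if and only if it is orientable. The threefold can be taken diffeomorphic to the connected sum of $k$ copies of $S^3\times S^3$, for every large $k$, and any finite list of $3$-manifolds is realized within one complex deformation class. This solves Nash's realization problem for Calabi--Yau threefolds which are not required to be K\"ahler.
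\end{abstract}

\noindent{\small Keywords: real structure, Calabi--Yau threefold, conifold transition, Dehn surgery.\\
AMS Classification: 14P25, 14J32, 32J17, 57K30.}

\section*{Introduction}

A \emph{real structure} on a connected complex manifold $Y$ is an antiholomorphic involution $c_Y$. Its fixed locus $\R Y$ is the \emph{real part} of $Y$. By the theorem of Nash and Tognoli \cite{Na,To}, every closed manifold is a real part, and Nash asked whether $Y$ can be chosen rational. In dimension three, Koll\'ar showed that the answer is negative for projective $Y$ \cite{Ko1}, and positive once projectivity is dropped \cite{Ko3}.

The same realization problem arises for threefolds with trivial canonical bundle, see \cite{Ko2} for the projective setting. There is one evident obstruction. If $Y$ is compact, a holomorphic volume form $\Omega$ can be scaled so that $c_Y^*\Omega=\overline\Omega$, and it then orients $\R Y$. We show that among compact complex threefolds there is no other obstruction, see Theorem \ref{main} for a more precise statement.

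\begin{theo}\label{intro}
Let $M$ be a closed connected orientable $3$-manifold. For every large enough integer $k$, the manifold $\#_k(S^3\times S^3)$ carries a complex structure with trivial canonical bundle and a real structure whose real part is diffeomorphic to $M$.
\end{theo}

\begin{cor}\label{corintro}
A closed connected $3$-manifold is the real part of a compact complex threefold with trivial canonical bundle if and only if it is orientable.
\end{cor}

The closest earlier result is due to Bryant \cite{Br}, who realized every closed orientable $3$-manifold as the real part of a Calabi--Yau threefold which is a small, non-compact neighbourhood of it. For compact threefolds, the results known to us describe the real parts in particular families, see for instance \cite{CM,AP}. The threefolds of Theorem \ref{intro} have $b_2=0$. They are therefore not K\"ahler, and the projective problem is not settled here.

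Complex structures on $\#_k(S^3\times S^3)$ come from the conifold transitions of Clemens and Friedman \cite{Cl,F1,F2}, which contract rational curves and smooth the resulting nodes. We apply such transitions to a fibre product of rational elliptic surfaces, of the kind introduced by Schoen \cite{Sc}. Along a real curve, the transition acts on the real part by a Dehn surgery. The idea of changing a real part along real rational curves is Koll\'ar's \cite{Ko3}. He works in rational threefolds, where rational curves approximate every knot. Our curves are rigid, and we can only approximate knots taken from a fixed four-dimensional family, each with two possible framings. The main step is to prove that these surgeries already yield every orientable $3$-manifold.

Section 1 recalls the smoothing of nodes and constructs the fibre products. Section 2 describes the effect of a real transition and states our results, which are proved in Section 3. Section 4 deals with Hermitian metrics on the threefolds obtained.

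\tableofcontents

\section{Conifold transitions and elliptic surfaces}

\subsection{Smoothing of nodes}\label{nodes}

Let $X$ be a simply connected smooth projective threefold with trivial canonical bundle. A \emph{$(-1,-1)$-curve} is a smooth rational curve with normal bundle $\mathcal O(-1)\oplus\mathcal O(-1)$. Disjoint such curves $E_1,\dots,E_\nu$ can be contracted to the nodes of a compact complex space $X_0$. Let $\mathcal X\to(B,0)$ be the Kuranishi family of $X_0$. Near the $i$-th node, it has the form $Q_i(x)=\tau_i(s)$, where $Q_i$ is a non-degenerate quadratic form on $\C^4$, $s\in B$ and $\tau_i(0)=0$. We use the following theorem of Friedman, Kawamata and Tian \cite{F1,F2,Ka,Ti}.

\begin{theo}\label{smoothing}
The germ $B$ is smooth. Up to multiplying the $\tau_i$ by non-zero constants, the image of $(d\tau_1,\dots,d\tau_\nu):T_0B\to\C^\nu$ is
$$\Big\{\lambda\in\C^\nu\ \Big|\ \sum\lambda_i[E_i]=0\text{ in }H_2(X;\C)\Big\}.$$
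\end{theo}

We record two standard complements. First, $\omega_{X_0}$ is trivial and $H^1(X_0;\mathcal O)=0$. A generator of $\omega_{X_0}$ thus extends to the nearby fibres, and the smooth ones have trivial canonical bundle. Second, a holomorphic vector field on $X_0$ extends to $X$ by Hartogs' theorem, and $H^0(X;TX)=H^0(X;\Omega^2)=0$. Hence $X_0$ has no non-zero vector field, and the family $\mathcal X$ is universal, see \cite{Pa}.

\subsection{Two families of real elliptic surfaces}\label{surfaces}

Let $[u:v]$ be coordinates on $\C P^1$. A real binary form is also viewed as a function of $t\in\R$, through $(u,v)=(\cos t,\sin t)$. Define real cubic forms $p_1,p_2,q$ by
$$p_1+ip_2=e^{i\pi/4}(u+iv)^3,\qquad q=L\,v(u^2+v^2).$$
Fix $L>0$ so large that each of the forms $q\pm p_j$ has exactly one zero on $\R P^1$, which is simple. Then $q^2-p_j^2=g_jb_j$, where $g_j$ is a product of two real linear forms and $b_j$ is a positive definite quartic form. In particular, $g_j$ and $b_j$ have no common zero on $\C P^1$.

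For $j\in\{1,2\}$, $\epsilon>0$ and a real quadratic form $a$, let $S_j\to\C P^1$ be the Weierstrass fibration
\begin{equation}\label{weier}
y^2=x(x-\epsilon^2g_j)(x+a)+b_jx+\epsilon^2p_j^2,
\end{equation}
where $x$ and $y$ take values in $\mathcal O(2)$ and $\mathcal O(3)$. Besides the zero section $O$, it has the real sections
$$P_j=(0,\epsilon p_j),\qquad P'_j=(\epsilon^2g_j,\epsilon q).$$

\begin{lemma}
For every $\epsilon>0$ and generic $a$, the surface $S_j$ is smooth.
\end{lemma}

\begin{proof}
A Weierstrass fibration is smooth along $O$. By Bertini's theorem, for generic $a$ the singular points satisfy $x=0$ or $x=\epsilon^2g_j$. At a singular point, $y$ and the $x$-derivative of the right hand side of (\ref{weier}) vanish. For $x=0$, this gives $p_j=0$ and $b_j-\epsilon^2g_ja=0$. For $x=\epsilon^2g_j$, it gives $q=0$ and $b_j+\epsilon^2g_j(\epsilon^2g_j+a)=0$. The form $p_jq$ has finitely many zeros, and $b_j$, $g_j$ never vanish together. A generic $a$ therefore excludes both cases.
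\end{proof}

We always choose $a$ in this way. Then $S_j$ is a rational elliptic surface with irreducible fibres, and we use the following classical facts, see \cite{SS}. The fibre class $F_j$ is anticanonical. The sections are $(-1)$-curves, and their classes generate $H_2(S_j;\Z)$. There is a group isomorphism $s\mapsto w$ from the group $MW_j$ of sections onto the even lattice $\langle O,F_j\rangle^\perp$ of rank $8$, such that
\begin{equation}\label{class}
[s]=[O]+w-\tfrac12(w\cdot w)F_j.
\end{equation}

For $(\epsilon,a)=(0,0)$, equation (\ref{weier}) reads $y^2=x^3+b_jx$. Over each real $t$, this is a smooth curve with connected real part, and the same holds for small $(\epsilon,a)$. Integrating $dx/y$ from $O$ and dividing by the positive real period, we identify this real part with the group $\R/\Z$. Call $\theta_j$ this coordinate. Since $y$ has odd degree in $(u,v)$, we get
$$\R S_j=(\R\times\R/\Z)\big/\,(t,\theta_j)\sim(t+\pi,-\theta_j),$$
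which is a Klein bottle.

Let $\varpi_j(t)>0$ be the real period of $dx/y$ on $y^2=x^3+b_j(t)x$. Put $\rho_j=2/(b_j\varpi_j)$, a smooth positive $\pi$-periodic function, and
$$V_j=\{\rho_j(\alpha p_j+\beta q)\mid\alpha,\beta\in\R\}.$$
This space of functions does not depend on $\epsilon$ or $a$.

\begin{lemma}\label{approx}
Let $c\in\frac12\Z$ and $f\in V_j$. For $(\epsilon,a)$ small enough, $S_j$ has a real section along which $\theta_j$ is as close as we wish to $c+f$, in the $C^1$ topology.
\end{lemma}

\begin{proof}
In each real fibre, the point with $y=0$ has $\theta_j=\frac12$. Near it, $y$ is a local coordinate and $dx/y=2\,dy/G'(x)$, where $G$ is the right hand side of (\ref{weier}). By the implicit function theorem, $G'(x)$ is there a smooth function of $(t,y,\epsilon,a)$, equal to $b_j(t)$ when $(y,\epsilon,a)=0$. Hence, in the $C^1$ topology as $(\epsilon,a)\to0$,
$$\theta_j(P_j)=\tfrac12+\epsilon(\rho_jp_j+o(1)),\qquad
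\theta_j(P'_j)=\tfrac12+\epsilon(\rho_jq+o(1)).$$
Write $f=\rho_j(\alpha p_j+\beta q)$. Choose integers $m,m'$ with $|m-\alpha/\epsilon|\le1$, $|m'-\beta/\epsilon|\le1$ and $m+m'\equiv2c \bmod 2$. The section $mP_j+m'P'_j$ has the required property.
\end{proof}

\subsection{Fibre products}\label{products}

For $\phi\in PGL_2(\R)$, let $X_\phi\subset S_1\times S_2$ be the fibre product obtained by identifying the two bases through $\phi$. Assume that no singular fibre of $S_1$ is matched with a singular fibre of $S_2$. Then $X_\phi$ is a smooth real anticanonical divisor of $S_1\times S_2$, so its canonical bundle is trivial. A pair $(s_1,s_2)\in MW_1\times MW_2$ defines a curve in $X_\phi$ with normal bundle $N_{s_1}\oplus N_{s_2}$, hence a $(-1,-1)$-curve. Set
$$H=\{(\alpha_1,\alpha_2)\in H_2(S_1;\Z)\oplus H_2(S_2;\Z)\mid\alpha_1\cdot F_1=\alpha_2\cdot F_2\}.$$
The topology of $X_\phi$ is well known \cite{Sc}. We include the argument because we need integer coefficients.

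\begin{lemma}\label{topX}
The threefold $X_\phi$ is simply connected, $\chi(X_\phi)=0$, and the two projections induce an isomorphism $H_2(X_\phi;\Z)\cong H$.
\end{lemma}

\begin{proof}
Cut the base into two discs, the $j$-th of which contains the critical values of $S_j$ in its interior. Let $S_j^0$ be the part of $S_j$ over the $j$-th disc, and trivialize $S_j$ over the other disc, with fibre $T_j$. Then
$$X_\phi=(S_1^0\times T_2)\cup_{S^1\times T_1\times T_2}(T_1\times S_2^0),$$
so that $\chi(X_\phi)=0$. The group $\pi_1(S_j^0)$ is normally generated by a meridian of the removed fibre, and this meridian bounds a disc in $O$. Thus $S_j^0$ is simply connected, and so is $X_\phi$ by van Kampen's theorem.

Let $R_j\subset H_2(S_j^0)$ be the image of $[S^1]\times H_1(T_j)$. The Mayer--Vietoris sequence of $S_j$ identifies $H_2(S_j^0)/R_j$ with $F_j^\perp$. That of $X_\phi$ gives
$$0\to H_2(S_1^0)/R_1\oplus H_2(S_2^0)/R_2\to H_2(X_\phi)\to\Z\to0,$$
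where the last map is the degree over the base. The projections map this sequence to $0\to F_1^\perp\oplus F_2^\perp\to H\to\Z\to0$, and the five lemma concludes.
\end{proof}

\section{Main results}

\subsection{Real conifold transitions}

Let $X$ be as in \S\ref{nodes}, with a real structure $c_X$. Let $C$ be a real $(-1,-1)$-curve with $\R C\ne\emptyset$. The real subbundles $\mathcal O(-1)\subset N_C$ are parametrized by a circle, so their real parts define a M\"obius band along the knot $\R C$, unique up to isotopy. This is a case of the ribbon that Welschinger attaches to a real rational curve with balanced normal bundle \cite[\S2.2]{We}. Adding half a twist to the ribbon, in one direction or the other, gives two framings of $\R C$. We call them its \emph{adjacent framings}.

The local model used in the next proof is classical. Its real forms are discussed for instance in \cite{HH}.

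\begin{prop}\label{transition}
Assume that $\chi(X)=0$. Let $C_1,\dots,C_n$, $D_1,\dots,D_m$, $c_X(D_1),\dots,c_X(D_m)$ be $n+2m$ pairwise disjoint $(-1,-1)$-curves. Assume that the $C_i$ are real with non-empty real parts, and that the classes $[D_l]$ generate $H_2(X;\Z)$. Let $X_0$ be the contraction of all these curves.

1) The smooth fibres of $\mathcal X\to B$ are deformation equivalent to each other and diffeomorphic to $\#_{n+2m+1}(S^3\times S^3)$.

2) Choose an adjacent framing on each knot $\R C_i$. Then some smooth fibre has a real structure whose real part is obtained from $\R X$ by surgery on this framed link.
\end{prop}

\begin{proof}
Each of the families $([D_l])$ and $([c_X(D_l)])$ spans $H_2(X;\C)$. By Theorem \ref{smoothing}, none of the differentials $d\tau_i$ vanishes, and those attached to $C_1,\dots,C_n$ are linearly independent. The smooth fibres are parametrized by the complement of the hypersurfaces $\tau_i=0$, which is connected.

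A smooth fibre $Y$ is obtained from $X$ by replacing a neighbourhood $S^2\times D^4$ of each curve with $D^3\times S^3$. It is thus simply connected, and $H_2(Y;\Z)$ is the quotient of $H_2(X;\Z)$ by the classes of the curves, which is zero. Moreover $\chi(Y)=-2(n+2m)$. A closed smooth $2$-connected $6$-manifold with Euler characteristic $2-2k$ is diffeomorphic to $\#_k(S^3\times S^3)$, see \cite{Wa}. This proves 1).

The involution $c_X$ descends to $X_0$. By universality, it extends to an antiholomorphic involution of $\mathcal X$ covering one of $B$. The fibres over the fixed locus $\R B$ are then real.

Consider the node coming from $C_i$. Real generators of its maximal ideal, extended to real functions on $\mathcal X$, embed $\mathcal X$ locally as a real hypersurface of $\C^4\times B$. By the real analytic Morse lemma with parameters, we can thus choose the normal form $Q_i(x)=\tau_i(s)$ to be real. The quadric surface $Q_i=0$ is $P(N_{C_i})$, whose real part is a torus, so $Q_i$ has signature $(2,2)$. The real family is therefore given by
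$$\det A=\tau_i(s),\qquad A\in M_2(\R),\ s\in\R B.$$
The forms $d\tau_1,\dots,d\tau_n$ are real and independent. Hence there is $\xi\in T_0\R B$ on which they take any prescribed signs, and on which none of the other $d\tau_i$ vanishes. Let $Y$ be the fibre over a nearby point of a real analytic arc leaving $0$ in the direction $\xi$. It is smooth. By Ehresmann's theorem, $\R Y$ is obtained from $\R X$ by replacing a tubular neighbourhood of each $\R C_i$ with the intersection of $\{\det A=\tau_i\}$ and a ball.

It remains to find the slopes. Up to transposition, $X$ is near $C_i$ the standard small resolution $\{(A,\Lambda)\mid \Lambda\in\C P^1,\ \mathrm{im}\,A\subset \Lambda\}$. Identify $\R^2$ with $\C$. Up to scale, the boundary of the tubular neighbourhood consists of the maps
$$A_{\varphi,\psi}:z\mapsto e^{i\varphi}\,\mathrm{Re}(e^{-i\psi}z).$$
The knot is traversed once as $\varphi$ runs through $[0,\pi]$, and the ribbon is given by a constant $\psi$. The adjacent framings are thus the closed curves $\psi=\varphi$ and $\psi=-\varphi$.

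Write $Az=\alpha z+\beta\bar z$, so that $\det A=|\alpha|^2-|\beta|^2$. For $A_{\varphi,\psi}$ we have $\arg\alpha=\varphi-\psi$ and $\arg\beta=\varphi+\psi$. If $\tau_i>0$, the piece glued in is a solid torus whose meridian discs are the level sets of $\arg\alpha$. If $\tau_i<0$, they are the level sets of $\arg\beta$. The two signs of $\tau_i$ therefore give the surgeries along the two adjacent framings, which proves 2).
\end{proof}

\subsection{Statement of the results}

\begin{theo}\label{main}
Let $M_1,\dots,M_N$ be closed connected orientable $3$-manifolds. For every large enough $k$, there are compact complex threefolds $Y_1,\dots,Y_N$ with real structures such that:

1) each $Y_i$ has trivial canonical bundle and is diffeomorphic to $\#_k(S^3\times S^3)$;

2) $\R Y_i$ is diffeomorphic to $M_i$;

3) the $Y_i$ are smoothings of one nodal threefold, and are deformation equivalent as complex manifolds.
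\end{theo}

Theorem \ref{intro} is the case $N=1$, and Corollary \ref{corintro} follows from it. The third assertion has the following consequence.

\begin{cor}
There is no uniform bound on the number of topological types of real parts in a deformation class of compact simply connected complex threefolds with trivial canonical bundle. \qed
\end{cor}

\begin{rem}
The lower bound on $k$ must depend on the $3$-manifolds, since Smith's inequality gives $k\ge\dim H_1(M_i;\Z/2\Z)$. We do not know the optimal bound, nor whether every disconnected closed orientable $3$-manifold can be realized.
\end{rem}

\section{Proof of Theorem \ref{main}}

With the coordinate $z=\theta_1+i\theta_2$, the fibre product of $\R S_1$ and $\R S_2$ over $\R P^1$ is the flat manifold
$$\Sigma=(\R\times\C/\Z[i])\big/\,(t,z)\sim(t+\pi,-z),$$
which we orient by $dt\wedge d\theta_1\wedge d\theta_2$. Put $W=V_1+iV_2$. This is a four-dimensional real vector space of functions $\R\to\C$, all of which change sign under $t\mapsto t+\pi$. A \emph{strand} is the knot in $\Sigma$ given by the graph of $c+w$, where $c\in\frac12\Z[i]$ and $w\in W$. We use the same symbol for a strand and for its function.

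Let $e:\R\to\C^*$ be smooth with $e(t+\pi)=-e(t)$. Its \emph{index} is the odd integer $m$ such that $\arg e$ increases by $m\pi$ on $[0,\pi]$. As a normal vector field, $e$ defines on every strand a framing which depends only on $m$. We denote it by $f_m$ and view it as a homology class on the boundary of a tubular neighbourhood. If $\mu$ is the positive meridian, then
$$f_{m+2}=f_m+\mu.$$

\subsection{Surgery on strands}

\begin{lemma}\label{functions}
1) There is an interval $I$ around $0$ such that for every $t_0\in I$, the evaluation $V_j\to\R$ at $t_0$ is onto. Its kernel is spanned by a function $\phi_{j,t_0}$ which vanishes only on $t_0+\pi\Z$ and satisfies $\phi'_{j,t_0}(t_0)=1$.

2) For $m\in\{\pm1,\pm3\}$, the space $W$ contains a nowhere vanishing function $e_m$ of index $m$.
\end{lemma}

\begin{proof}
We have $q(t)=L\sin t$ and $p_j(0)\neq0$. For small $t_0$, the function
$$t\mapsto\sin t-\frac{\sin t_0}{p_j(t_0)}\,p_j(t)$$
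is $C^1$-close to $\sin t$. It thus has a single zero modulo $\pi$, namely $t_0$, which is simple. Multiplying it by $\rho_j$ and by a positive constant proves 1).

The function $\rho_1p_1+i\rho_2p_2$ has the same index as $p_1+ip_2$, which is $3$. For distinct $t_1,t_2\in I$, the real and imaginary parts of $\phi_{1,t_1}+i\phi_{2,t_2}$ have everywhere the same signs as those of $\sin(t-t_1)+i\sin(t-t_2)$. This function therefore vanishes nowhere and has index $\pm1$. Finally, $W$ is stable under complex conjugation, which reverses the index.
\end{proof}

We use the standard moves on surgery diagrams, see \cite[Chapter 5]{GS}, and in particular the following \emph{annulus rule}. Suppose that two components of a link cobound an annulus which misses the other components and induces the framing $f$ on both. Then surgeries with slopes $\mu+kf$ and $\mu+k'f$ on them amount to the single surgery with slope $\mu+(k+k')f$ on one of them. Indeed, surgery with slope $\mu+kf$ consists in cutting along a slightly larger annulus and regluing by the $k$-th power of a Dehn twist. The modification takes place in a neighbourhood of the annulus. When $k+k'=0$, both components can be erased.

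\begin{lemma}\label{three}
Surgery on a strand $K$ with framing $f_3$ or $f_{-3}$ can be replaced, inside any tubular neighbourhood of $K$, by surgery on three disjoint strands with framings in $\{f_1,f_{-1}\}$.
\end{lemma}

\begin{proof}
We treat $f_3$; for $f_{-3}$, change the signs of all indices. Take $0<\delta'\ll\delta\ll1$. Give the framing $f_1$ to $K$ and to $K+\delta'e_3$, and the framing $f_{-1}$ to $K+\delta e_1$.

The first two strands cobound an annulus inducing $f_3$, and $f_1=-(\mu-f_3)$. They combine into $K$ with slope $\mu-2f_3=-(\mu+2f_1)$. Next, $K$ and $K+\delta e_1$ cobound an annulus inducing $f_1$, and $f_{-1}=-(\mu-f_1)$. They combine into $K$ with slope $\mu+f_1=f_3$.
\end{proof}

\begin{lemma}\label{sphere}
Surgery on the constant strands $0$, $\frac12$, $\frac i2$, with respective framings $f_{-1},f_{-1},f_1$, turns $\Sigma$ into $S^3$.
\end{lemma}

\begin{proof}
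The curves $z=\mathrm{const}$ define a Seifert fibration of $\Sigma$ over $S^2$. Its exceptional fibres are the four constant strands, which we number in the order $0,\frac12,\frac i2,\frac{1+i}2$. Near each of them, a regular fibre has class $\lambda=f_1+f_{-1}$, which meets $f_{\pm1}$ once. The surgered manifold is therefore Seifert fibred over $S^2$ with a single exceptional fibre. It is a union of two solid tori, so it suffices to show that its first homology group vanishes.

The complement of the four strands is the product of a circle and a planar surface. Its first homology group is torsion free, and is generated by $\lambda$ and by the framings $x_1,\dots,x_4$ of type $f_1$. The four meridians $2x_l-\lambda$ together bound a punctured fibre $t=\mathrm{const}$. Hence $x_1+x_2+x_3+x_4=2\lambda$. The four fillings add the relations $x_1=\lambda$, $x_2=\lambda$, $x_3=0$ and $2x_4=\lambda$. We obtain $x_4=0$, then $\lambda=0$, and all generators vanish.
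\end{proof}

\subsection{Genericity arguments}

\begin{prop}\label{curves}
Let $\mathcal L\subset\Sigma$ be a union of $n$ disjoint strands. For every large enough $m$, there are a threefold $X=X_\phi$ and curves $C_1,\dots,C_n,D_1,\dots,D_m$ as in Proposition \ref{transition}, together with a diffeomorphism $(\R X,\bigcup\R C_i)\cong(\Sigma,\mathcal L)$ which takes the adjacent framings to $f_1$ and $f_{-1}$.
\end{prop}

\begin{proof}
After adding small elements of $W$ to the strands, we may assume that their $\theta_1$-components are pairwise distinct functions, and likewise their $\theta_2$-components. Lemma \ref{approx} gives surfaces $S_1,S_2$ and pairs of real sections $C_i\in MW_1\times MW_2$ whose real parts are $C^1$-close to the strands. For each $j$, the $j$-th components of the $C_i$ are pairwise distinct.

The real sections form a subgroup of $MW_j$ of rank less than $8$. Otherwise all sections would be real, since $MW_j$ is torsion free. The real structure would then act by $-1$ on $H_2(S_j;\Z)$, and the Lefschetz formula would give $\chi(\R S_j)=-8$, whereas $\R S_j$ is a Klein bottle. It follows that for every prime $p$, each coset of $p\,MW_j$ contains infinitely many non-real sections.

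We now choose the pairs $D_l$ one at a time, in such a way that, for each $j$, the $j$-th components of all the $D_l$ and of their conjugates are pairwise distinct. Suppose that the classes chosen so far generate a proper subgroup $H'\subset H$, and take a prime $p$ with $H'+pH\ne H$. The classes of all pairs of sections generate $H$, so one of them lies outside $H'+pH$. By (\ref{class}), adding elements of $p\,MW_j$ to its components does not change its class modulo $pH$. We can thus make these components non-real, and different from those already chosen and from their conjugates. The resulting pair enlarges $H'$. Since $H$ is finitely generated, we reach $H'=H$ after finitely many steps. We can then add as many further pairs as we like.

Let $\Gamma_j\subset\C P^1$ be the finite set of points over which either $S_j$ has a singular fibre, or two of the $n+2m$ distinct sections of $S_j$ under consideration meet. The group $PGL_2(\R)$ is Zariski dense in $PGL_2(\C)$. There is therefore $\phi\in PGL_2(\R)$, arbitrarily close to the identity, which matches no point of $\Gamma_1$ with a point of $\Gamma_2$. Then $X_\phi$ is smooth and the $n+2m$ curves are pairwise disjoint. The other hypotheses of Proposition \ref{transition} follow from Lemma \ref{topX}.

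For $\phi$ close to the identity, the coordinates $(t,\theta_1,\theta_2)$ identify $\R X_\phi$ with $\Sigma$, and the knots $\R C_i$ remain $C^1$-close to the strands. The ribbon of $C_i=(s_1,s_2)$ is given by the summand $N_{s_1}$, that is by the constant direction $\partial/\partial\theta_1$. The adjacent framings are thus given by $e^{it}$ and $e^{-it}$, of indices $1$ and $-1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Take a link of $n$ strands given by Proposition \ref{universal} below. Propositions \ref{curves} and \ref{transition} give threefolds $Y_1,\dots,Y_N$ with the required properties and $k=n+2m+1$, for every large $m$. Since $n$ can be chosen of either parity, every large $k$ occurs.
\end{proof}

\begin{prop}\label{universal}
Let $M_1,\dots,M_N$ be closed connected orientable $3$-manifolds. There is a finite union $\mathcal L\subset\Sigma$ of disjoint strands such that each $M_i$ is obtained by surgery on $\mathcal L$, for a suitable choice of framings in $\{f_1,f_{-1}\}$. The number of strands can be chosen of either parity.
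\end{prop}

\begin{proof}
\emph{Step 1: a surgery diagram in $S^3$.}
Let $S^1\times\C\subset S^3$ be an unknotted open solid torus whose product framing is the Seifert framing. Consider the circles $S^1\times\{l\}$, $1\le l\le n$, with coefficient $0$. An \emph{interval curve} is the boundary of a rectangle
$$\{t\}\times\{w\mid l'-\tfrac12\le\mathrm{Re}\,w\le l''+\tfrac12,\ |\mathrm{Im}\,w|\le1\},\qquad 1\le l'\le l''\le n.$$
Surgery with coefficient $\pm1$ on such a curve inserts a full twist, of sign $\mp$, on the circles numbered $l',\dots,l''$, and changes their coefficients by $\mp1$.

These full twists $T_{l',l''}$ generate the pure braid group. Indeed, $T_{l',l''-1}^{-1}T_{l',l''}$ is the product $A_{l',l''}A_{l'+1,l''}\cdots A_{l''-1,l''}$ of Artin generators, and each Artin generator is a quotient of two such products. The curves with $l'=l''$ adjust the coefficients. Hence every integral surgery on a closed pure braid is obtained from our $n$ circles and finitely many interval curves with coefficients $\pm1$, placed at distinct values of $t$.

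Every closed connected orientable $3$-manifold results from an integral surgery on a closed pure braid. This is the theorem of Lickorish \cite{Li}, in the form stated in \cite[\S2]{Et}. Place such braids for $M_1,\dots,M_N$ side by side, and present the resulting framed braid as above. Then add around each of the $n$ circles two more meridians, with coefficients $+1$ and $-1$. Their effects cancel. If the coefficient $+1$ is replaced by $0$, however, this meridian cancels the component that it surrounds, and the other meridian becomes a split unknot with coefficient $-1$. We can thus delete all the braids but one.

We have obtained interval curves $\gamma_1,\dots,\gamma_s$ and signs $\sigma_1,\dots,\sigma_s$ with the following property. Each $M_i$ is the result of surgery on the $n$ circles with coefficient $0$, and on the curves $\gamma_k$ with suitable coefficients in $\{\sigma_k,0\}$.

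\medskip\noindent\emph{Step 2: the $n$ circles as strands.}
Start with the three strands of Lemma \ref{sphere}, so that the ambient manifold becomes $S^3$. Let $z_0=\delta_0e_{-1}$, with $\delta_0>0$ small. This strand is parallel to the surgery slope of the strand $0$. It therefore bounds a disc in $S^3$ which induces the framing $f_{-1}$. A thin tube $U$ around $z_0$ is thus an unknotted solid torus. In the coordinates $(t\bmod\pi,w)$ defined by $z=z_0(t)+we_{-1}(t)$, its product framing is the Seifert framing.

By Lemma \ref{functions}, there is $\zeta\in W$ with $\zeta(0)=ie_{-1}(0)$. Put $\zeta_l=le_{-1}+\kappa l^2\zeta$ for $1\le l\le n$, where $\kappa>0$ is so small that $|\zeta_l/e_{-1}-l|<\frac14$ everywhere. We add the strands
$$K_l=z_0+\eta\zeta_l,\qquad\text{with framing }f_{-1},$$
where $\eta>0$ will be chosen last. Draw the curves $\gamma_k$ in the coordinate $w/\eta$, at times $t_1<\dots<t_s$ in $I$. Letting $\kappa$ go to zero gives an isotopy from the $K_l$ to the circles of Step 1, in the complement of the $\gamma_k$. It remains to replace each $\gamma_k$ with strands.

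The points $\zeta_l(0)/e_{-1}(0)=l+i\kappa l^2$ lie on a parabola, so every set of consecutive ones is cut off from the others by a line. We take the $t_k$ so close to $0$ that the same is true of the points $\zeta_l(t_k)$. Let $\mathcal I_k$ be the set of indices enclosed by $\gamma_k$. There is then a non-zero real linear form $h_k$ on $\C$ with
\begin{equation}\label{separate}
h_k(\zeta_l(t_k))<h_k(\zeta_{l'}(t_k))\qquad\text{for }l\in\mathcal I_k,\ l'\notin\mathcal I_k.
\end{equation}
This is an open condition on $h_k$, and we may also require $h_k(e_{\pm1}(t_k))\ne0$. Choose a small vector $d_k\ne0$ in the kernel of $h_k$, and put
$$\psi_k=(\mathrm{Re}\,d_k)\,\phi_{1,t_k}+i(\mathrm{Im}\,d_k)\,\phi_{2,t_k},\qquad z_k=z_0+\psi_k.$$
The strand $z_k$ lies in $U$ and meets $z_0$ only at time $t_k$, where $\psi'_k(t_k)=d_k$.

We can make $z_1,\dots,z_s$ pairwise disjoint. Indeed, for $k'<k$, an equality $\psi_k(t)=\psi_{k'}(t)$ forces $t\notin t_k+\pi\Z$, and then determines $d_k$ as a smooth function of $t$. This excludes a set of measure zero from the open set of possible vectors $d_k$. Fix disjoint tubes $U_k\subset U$ around the strands $z_k$.

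\medskip\noindent\emph{Step 3: three strands for each interval curve.}
Fix $k$ and write $\sigma,h,d,\psi$ for $\sigma_k,h_k,d_k,\psi_k$. Let $e$ and $e'$ be the real multiples of $e_{-\sigma}$ and $e_\sigma$ such that $h(e(t_k))=1$ and $h(e'(t_k))=-1$. By (\ref{separate}), there are numbers $r_0<r_1<r_2<r_3$ such that $h(\zeta_l(t_k))$ lies in $(r_1,r_2)$ for $l\in\mathcal I_k$, and exceeds $r_3$ for $l\notin\mathcal I_k$. Consider the strands
$$\begin{array}{ll}
J=z_k+\eta r_0e&\text{with framing }f_{-\sigma},\\
J'=z_k+\eta r_3e&\text{with framing }f_\sigma\text{ or }f_{-\sigma},\\
J''=J+\delta e'&\text{with framing }f_{3\sigma},
\end{array}$$
and the annuli
$$A=\{z_k+\eta re\mid r_0\le r\le r_3\},\qquad A'=\{J+re'\mid0\le r\le\delta\}.$$
The map $(t,r)\mapsto\psi(t)+re'(t)$ has an invertible differential at $(t_k,0)$. We fix $\delta>0$ so small that this point is its only zero in $[t_k-\frac\pi2,t_k+\frac\pi2]\times[0,\delta]$, and that $z_k+re'$ lies in the interior of $U_k$ for $0\le r\le\delta$. For small $\eta$, both annuli lie in $U_k$, and $J''$ misses $A$.

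We locate their intersections with the strands $K_l$. A point of $A'\cap K_l$ satisfies
$$\psi(t)+re'(t)=\eta\,(\zeta_l(t)-r_0e(t)).$$
By the choice of $\delta$, both $t-t_k$ and $r$ are $O(\eta)$. Applying $h$ and dividing by $\eta$, we get $-r/\eta=h(\zeta_l(t_k))-r_0+O(\eta)$. The right hand side is positive, whereas $r\ge0$. Hence $A'$ misses every $K_l$.

A point of $A\cap K_l$ satisfies $\psi(t)=\eta(\zeta_l(t)-re(t))$, so that $\vartheta=(t-t_k)/\eta$ is bounded. As $\eta\to0$, this equation divided by $\eta$ converges in $C^1$ to
$$\vartheta d+re(t_k)=\zeta_l(t_k).$$
The limit has a unique solution, which is non-degenerate and has $r=h(\zeta_l(t_k))$. Thus $K_l$ misses $A$ if $l\notin\mathcal I_k$, and meets it exactly once otherwise. For a large constant $\vartheta_0$ independent of $\eta$, all these intersection points lie in the interior of the rectangle
$$R=\{|t-t_k|\le\vartheta_0\eta,\ r_1\le r\le r_2\}\subset A.$$
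In particular, all our strands are disjoint. Moreover $R$ misses $A'$, because for $t$ near $t_k$ the quantity $h(z-J(t))$ is positive on $R$ and non-positive on $A'$.

\medskip\noindent\emph{Step 4: these three strands replace $\gamma_k$.}
Perform the surgery on $J$ in a very thin tube. The annulus $A$ induces the surgery framing $f_{-\sigma}$, so it is capped off to a disc bounded by $J'$. This disc meets the other components of the link only in the interior of $R$. We can therefore move $J'$ inside the disc to $\partial R$. Since $f_\sigma=f_{-\sigma}+\sigma\mu$, the coefficient of $\partial R$ relative to $R$ is $\sigma$ or $0$, according to the framing chosen on $J'$.

After this move, the annulus $A'$ misses all components other than $J$ and $J''$. It induces the framing $f_\sigma$, and up to sign the slopes on $J$ and $J''$ are $\mu-\sigma f_\sigma$ and $\mu+\sigma f_\sigma$. The annulus rule erases both. All this takes place in $U_k$, so the different values of $k$ do not interfere.

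Finally, use the coordinates $\vartheta$ and $(z-z_0(t))/\eta$. As $\eta\to0$, the strands $K_l$ converge in $C^1$, on compact sets, to the lines $\R\times\{\zeta_l(t_k)\}$. The rectangle $R$ converges to the parallelogram
$$\{(\vartheta,\vartheta d+re(t_k))\mid|\vartheta|\le\vartheta_0,\ r_1\le r\le r_2\}.$$
Slide its boundary parallel to these lines into the plane $\vartheta=0$. We obtain a convex curve enclosing exactly the points $\zeta_l(t_k)$ with $l\in\mathcal I_k$. The curve $\gamma_k$ is convex and encloses the same points. The two are isotopic in the complement of all the points, since both shrink to the boundary of a small neighbourhood of the convex hull of the enclosed ones. Hence, for small $\eta$, the curve $\partial R$ is isotopic to $\gamma_k$ in the complement of the $K_l$. The isotopy takes place in a small ball contained in $U_k$, and so preserves the Seifert framing.

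\medskip\noindent\emph{Step 5: conclusion.}
By Lemma \ref{three}, each $J''$ can be replaced with three strands framed by $f_{\pm1}$. We get a link $\mathcal L$ all of whose framings lie in $\{f_1,f_{-1}\}$. By Steps 1 and 4, suitable framings of the strands $J'$ produce each of the $M_i$.

To change the parity of the number of strands, add the strand $-z_0$ with framing $f_1$. In the sphere of Lemma \ref{sphere}, it bounds a disc which misses $U$, and it has coefficient $+1$. It therefore does not change the result of the surgery.
\end{proof}

\section{A study of Hermitian metrics on the threefolds $Y_i$}

A Hermitian metric on a complex threefold, with fundamental form $\omega$, is \emph{balanced} if $d(\omega^2)=0$. This is the usual substitute for the K\"ahler condition after a conifold transition. As in \cite{CGPY}, a $3$-dimensional submanifold on which $\omega$ and $\mathrm{Im}\,\Omega$ vanish is called \emph{special Lagrangian}. The real structures constructed above are compatible with this geometry.

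\begin{prop}
Each threefold $Y=Y_i$ of Theorem \ref{main} can be chosen to carry a balanced metric for which $c_Y$ is an isometry. Its real part is then special Lagrangian.
\end{prop}

\begin{proof}
Fu, Li and Yau \cite{FLY} proved the following. If $X_0$ is obtained from a K\"ahler Calabi--Yau threefold by contracting disjoint $(-1,-1)$-curves, then the fibres of a smoothing of $X_0$ which are close enough to $X_0$ carry balanced metrics. We apply this to the complexification of the arc used in the proof of Proposition \ref{transition}, and obtain a balanced form $\omega_0$ on $Y$.

The form $\omega_1=-c_Y^*\omega_0$ is also positive and balanced. On a threefold, squaring is a bijection from positive $(1,1)$-forms to positive $(2,2)$-forms \cite{Mi}. There is thus a unique positive form $\omega$ with $\omega^2=\omega_0^2+\omega_1^2$. It is balanced, and uniqueness gives $c_Y^*\omega=-\omega$. Choose $\Omega$ with $c_Y^*\Omega=\overline\Omega$. Since $c_Y$ is the identity on $\R Y$, both $\omega$ and $\mathrm{Im}\,\Omega$ vanish there.
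\end{proof}

\end{document}
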